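\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\bv}{\mathbf v}
\newcommand{\vf}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Flat parametrizations of unbounded order]{Flat parametrizations of unbounded order for distributions of rank 3 and corank 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Monge problem asks whether the horizontal curves of a distribution can be put in one-to-one correspondence with arbitrary functions by formulas involving finitely many derivatives. For rank 2 distributions Cartan gave a finite criterion, and the number of derivatives is bounded in terms of the dimension. We show that both statements fail for rank 3 distributions in dimension 6. We exhibit left invariant distributions $D_\rho$ on $SO(3)\times SO(3)$, depending linearly on a real parameter, such that $D_\rho$ admits such a correspondence (is orbitally flat) if and only if $\rho$ is rational. Up to a bounded error, the least number of derivatives equals the length of the subtractive Euclidean algorithm for $\rho$. The proof uses the symplectification procedure: a parametrization singles out a family of abnormal extremals, and the linearization along these extremals produces a transformation lowering its order.
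\end{abstract}
\maketitle

\section{Introduction}

\subsection{Distributions and the Monge problem}
Let $D$ be a rank 3 distribution on a manifold $M$. Choose a function $t$ and a local basis $f_0,f_1,f_2$ of $D$ with $dt(f_0)=1$ and $dt(f_1)=dt(f_2)=0$. A horizontal curve parametrized by $t$ has velocity
\begin{equation}\label{sys}
u=f_0+u_1f_1+u_2f_2 .
\end{equation}
Thus $D$ is locally a control-affine system with two inputs and $\dim M-1$ states. Let $J^\infty(D)$ be the space of infinite jets of unparametrized horizontal curves. Its local coordinates are $x\in M$ and the $t$-derivatives $u_i^{(j)}$, $j\geq0$. Functions on it depend on finitely many coordinates. Functions of $x$ have \emph{order} $0$, and $u_i^{(j)}$ has order $j+1$.

An \emph{absolute equivalence} is a local isomorphism between two such jet spaces which preserves the line field spanned by the total derivative. The distribution $D$ is called \emph{orbitally flat}, or simply \emph{flat}, if some open subset of $J^\infty(D)$ is absolutely equivalent to an open subset of $J^\infty(\R,\R^2)$. (This is unrelated to flatness in Tanaka theory.) We denote the coordinates on the latter space by $s,y_1^{(k)},y_2^{(k)}$. The \emph{height} of a function is the largest $k$ such that it depends on $y^{(k)}$. The equivalence is determined by a map
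\[
x=x\bigl(s,y,y^{(1)},\dots,y^{(r)}\bigr),
\]
which we call a \emph{parametrization of height $r$}. The functions $s,y_1,y_2$ on $J^\infty(D)$ are its \emph{flat outputs}. The same definitions make sense in any rank.

The problem of recognizing flat distributions goes back to Monge. Hilbert \cite{H} showed that the equation $z'=(y'')^2$ has no parametrization. Cartan \cite{C} solved the problem in rank 2: near generic points a bracket generating rank 2 distribution is flat if and only if it is a Goursat distribution. His criterion consists of finitely many rank conditions, and it bounds the least height in terms of $\dim M$.

In higher rank the problem has been studied mostly in control theory \cite{FLMR}. The general necessary conditions of Sluis \cite{S}, Rouchon \cite{R} and Pomet \cite{P2} require the sets of admissible velocities to be ruled, which is automatic for distributions. Martin and Rouchon \cite{MR} proved that controllable driftless systems of corank 2 are differentially flat. For two-input systems with four states, Pomet \cite{P1} described those having flat outputs of order at most one, and Avanessoff and Pomet \cite{AP} excluded further parametrizations of small height. The obstacle to a general criterion is the following question (see \cite{FLMR2,MMR,AP}).

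\smallskip
\emph{Can the number of derivatives needed in flat outputs be bounded in terms of the number of states and the number of inputs?}
\smallskip

We answer it in the negative for absolute equivalence, that is, for orbital flatness. The question is also posed with the independent variable prescribed ($s=t$). That version is not decided here.

\subsection{The distributions $D_\rho$ and description of main results}
Put $G=SO(3)$ and identify its Lie algebra with $(\R^3,\times)$. For $\rho\in\R\setminus\{0,1\}$ let $D_\rho$ be the left invariant distribution on $G\times G$ given by the subspace
\[
\{(\bv,\rho\bv):\bv\in\R^3\}.
\]
Its horizontal curves describe two rigid bodies whose body angular velocities are proportional with ratio $\rho$. Its small growth vector is $(3,6)$.

The points $0,1,\rho$ cut out two adjacent segments. Replace the longer of the two lengths by their difference, and repeat until the lengths are equal. Let $d(\rho)$ be the number of steps. It is finite exactly when $\rho$ is rational, and $d(N)=N-2$ for an integer $N\geq2$.

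\begin{theorem}\label{main}
The distribution $D_\rho$ is flat if and only if $\rho$ is rational. More precisely:
\begin{enumerate}
\item every parametrization of $D_\rho$ has height at least $d(\rho)-2$;
\item if $\rho$ is rational, then near every jet from an open dense set $D_\rho$ has a parametrization of height at most $d(\rho)+4$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}
\item For every integer $N\geq 2$ the distribution $D_N$ is flat, but any flat outputs for it have order at least $N-7$. Hence there is no bound on the order for orbitally flat systems with five states and two inputs.
\item Flatness of $(3,6)$-distributions cannot be characterized by finitely many polynomial equations and inequalities on a finite jet of the distribution.
\end{enumerate}
\end{corollary}

To our knowledge, the $D_\rho$ with irrational $\rho$ are also the first $(3,6)$-distributions shown not to be flat. The dependence on the parameter resembles the termination of Laplace's cascade for the Euler--Poisson--Darboux equation.

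Our main tool is the symplectification procedure, which Kry\'nski and Zelenko \cite{KZ} used to construct canonical frames for distributions of odd rank and corank 2 (see also \cite{DZ} for rank 3). One assigns to a covector $\lambda\in D^\perp$ the kernel of the corresponding 2-form on $D$, passes to $\mathbb P(D^\perp)$, and studies how the vertical and the characteristic directions move relative to each other. In those papers the procedure serves the equivalence problem under diffeomorphisms. Here we apply it to transformations involving derivatives of arbitrary order.

Section 2 carries out the symplectification of $D_\rho$ and classifies certain families of abnormal extremals. Section 3 concerns any rank 3 distribution with 6-dimensional square. Starting from Hilbert's device of differentiating with respect to the highest derivatives, we attach a flag to a parametrization and prove that it has order at most one, apart from one exceptional case. In Section 4 we combine these results into a descent on the height which follows the Euclidean algorithm.

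All objects are $C^\infty$ and all considerations are local. We shrink open sets without comment, so that the finitely many ranks under consideration are constant.

\section{Symplectification procedure}

\subsection{Structure equations and abnormal extremals}
Choose distinct numbers $a_1,a_2,a_3$ with
\[
a_1+a_2+a_3=0,\qquad \rho=\frac{a_2-a_3}{a_1-a_3}.
\]
Let $P=G^3$, and let $M$ be its quotient by the diagonal right action of $G$. We identify $M$ with $G\times G$ by means of $(g_1g_3^{-1},g_2g_3^{-1})$. Define $\R^3$-valued forms $\omega_0,\omega_1,\omega_2$ on $P$ by
\[
\Omega_j:=g_j^{-1}dg_j=\omega_0+a_j\omega_1+a_j^2\omega_2,\qquad j=1,2,3.
\]
Then $D=D_\rho$ is the projection of $\{\omega_2=0\}$. Up to a diffeomorphism it is unchanged when the $a_j$ are permuted or rescaled, so it depends only on the ratio of the two gaps between them. The form $\omega_1$ identifies $P$ with a bundle of orthonormal frames of $D$.

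There are constants $c_0,c_1$ with $a_j^3=c_1a_j+c_0$ for all $j$. The Maurer--Cartan equations $d\Omega_j=-\frac12\Omega_j\times\Omega_j$ become
\begin{equation}\label{MC}
\begin{split}
d\omega_0+\tfrac12\omega_0\times\omega_0&=-c_0\,\omega_1\times\omega_2,\\
d\omega_1+\omega_0\times\omega_1&=-c_1\,\omega_1\times\omega_2-\tfrac12c_0\,\omega_2\times\omega_2,\\
d\omega_2+\omega_0\times\omega_2&=-\tfrac12\omega_1\times\omega_1-\tfrac12c_1\,\omega_2\times\omega_2 .
\end{split}
\end{equation}
In the standard basis $e_1,e_2,e_3$ write
\[
\omega_0=(\mu,-\nu,\beta),\qquad\omega_1=(\theta_1,\theta_2,\theta_3),\qquad\omega_2=(\vf_1,\vf_2,\vf_3).
\]
Modulo the products $\vf_i\wedge\vf_j$ we have
\begin{equation}\label{dphi}
\begin{gathered}
d\vf_1\equiv\nu\wedge\vf_3+\beta\wedge\vf_2-\theta_2\wedge\theta_3,\qquad
d\vf_2\equiv\mu\wedge\vf_3-\beta\wedge\vf_1+\theta_1\wedge\theta_3,\\
d\vf_3\equiv-\mu\wedge\vf_2-\nu\wedge\vf_1-\theta_1\wedge\theta_2,
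\end{gathered}
\end{equation}
and modulo the forms $\vf_i$ we have
\begin{equation}\label{dtheta}
\begin{gathered}
d\theta_1\equiv\nu\wedge\theta_3+\beta\wedge\theta_2,\quad
d\theta_2\equiv\mu\wedge\theta_3-\beta\wedge\theta_1,\quad
d\theta_3\equiv-\mu\wedge\theta_2-\nu\wedge\theta_1,\\
d\mu\equiv\nu\wedge\beta,\qquad d\nu\equiv\beta\wedge\mu,\qquad d\beta\equiv\mu\wedge\nu .
\end{gathered}
\end{equation}

The covector $\vf_1$ annihilates $D$, and the kernel of $d\vf_1|_D$ is spanned by the first vector of the frame. Hence $\mathbb P(D^\perp)$ is locally identified with the sphere bundle $S$ of $D$, the quotient of $P$ by the rotations about $e_1$. The form $\vf_1$ descends to $S$ and is proportional to the Liouville form. By \eqref{dphi}, the abnormal extremals are the projections to $S$ of the curves
\begin{equation}\label{abn}
g_j(t)=g_j(0)\exp(a_jte_1),\qquad j=1,2,3 .
\end{equation}

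\subsection{Linearization along abnormal extremals}
Let $B\subset P$ be a 7-dimensional submanifold projecting submersively to $M$, whose fibers are tangent to a vector field $V$ with
\[
\nu(V)=0,\qquad\mu(V)=1 .
\]
In each $\mathbb P(D_x)$ the first two vectors of the frames from $B$ span a one-parameter family of lines, and the first vector describes their envelope. Let $Q$ be the image of $B$ in $S$. If $\beta(V)\ne0$, then $Q$ is a hypersurface. If $\beta(V)\equiv0$, then $Q$ is a section of $S\to M$. We call $B$ an \emph{abnormal family} if $Q$ is foliated by abnormal extremals.

Let $B$ be an abnormal family and $g(0)\in B$. Take a first integral $F$ of the abnormal flow which vanishes on $Q$ and whose differential along the fiber of $S$ at $g(0)$ is $-\nu$. Identify $e_1^\perp$ with $\mathbb C$ by $e_2=1$, $e_3=i$, and mark the corresponding components by $\perp$. Since $F$, as a function on $P$, is invariant under the right translations \eqref{abn} and under the rotations about $e_1$, along the curve \eqref{abn} we have
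\begin{equation}\label{dF}
\begin{split}
dF&=\re\sum_j\zeta_je^{ia_jt}\,\Omega_j^\perp+c\,\vf_1\\
&=\re\bigl(\zeta\,\omega_0^\perp-i\zeta'\omega_1^\perp-\zeta''\omega_2^\perp\bigr)+c\,\vf_1,\qquad \zeta(t)=\sum_j\zeta_je^{ia_jt},
\end{split}
\end{equation}
with constants $\zeta_j\in\mathbb C$ and $c\in\R$.

Rotate the frames \eqref{abn} about $e_1$ through the angle $-\arg\zeta(t)$. In the new frames the vertical part of $dF$ is $-|\zeta|\nu$, so they form a curve in $B$. These curves are the trajectories of a vector field $C$ on $B$. In this section a prime denotes the derivative along $C$. Put $\zeta'/\zeta=\gamma+i\chi$. Then
\begin{equation}\label{C}
\omega_1(C)=e_1,\qquad\omega_2(C)=0,\qquad\omega_0(C)=-\chi e_1 .
\end{equation}
Since $dF$ vanishes on $B$, formula \eqref{dF} gives on $B$
\begin{equation}\label{nu}
\nu\equiv\chi\theta_2+\gamma\theta_3+(\chi'+2\gamma\chi)\vf_3\mod \vf_1,\vf_2 .
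\end{equation}
In particular, $\chi$ and $\gamma$ are functions on $B$.

Call the differences $a_i-a_j$, zero included, the \emph{roots}. We say that $\rho$ is \emph{resonant} if four times some nonzero root is a sum of two roots. Let $l_1\leq l_2$ be the gaps between the $a_j$. The sums of two roots are the numbers $ml_1+nl_2$ with integers $m,n$ such that $|m|,|n|,|m-n|\leq2$. It follows that $\rho$ is resonant exactly when $l_2/l_1\in\{1,\frac32,2,3,4,5\}$. Therefore
\begin{equation}\label{res}
\text{if }\rho\text{ is resonant, then }d(\rho)\leq4 .
\end{equation}
For nonresonant $\rho$ we have $l_1\neq l_2$. Hence all $a_j$ are nonzero, and so are the sums $a_j+a_k$ with $j\ne k$.

\begin{proposition}\label{class}
Assume that $\rho$ is not resonant and that an abnormal family $B$ satisfies
\begin{equation}\label{key}
\chi'+\gamma\chi+\tfrac12\chi\,V\chi=0 .
\end{equation}
Then, after renumbering, $\chi=a_3$ and $B$ is an open subset of $G\times G\times\{g_3(\sigma)\}$, where $g_3(\sigma)$ is a curve with
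\begin{equation}\label{curve}
g_3^{-1}dg_3=\bigl(e_1+\ve(\sigma)e_3\bigr)\,d\sigma
\end{equation}
for some function $\ve$.
\end{proposition}

\begin{proof}
Along a trajectory of $C$ put
\begin{equation}\label{W}
W=\chi|\zeta|^2=\im(\bar\zeta\zeta')=\sum_ja_j|\zeta_j|^2+\sum_{j<k}(a_j+a_k)\re\bigl(\zeta_k\bar\zeta_je^{i(a_k-a_j)t}\bigr).
\end{equation}
Equation \eqref{key} says that $W'=(\gamma-\frac12V\chi)W$. We first show that \emph{$W^4$ is a trigonometric polynomial whose frequencies are sums of two roots}.

{\bf 1) The case $\beta(V)\equiv0$.} Take a second first integral $\widetilde F$ vanishing on $Q$, independent of $F$. Let $\tilde\zeta$ be the corresponding function, and put $\Delta=\im(\bar\zeta\tilde\zeta)\neq0$. The trajectory defined by $F+\epsilon\widetilde F$ is obtained from \eqref{abn} by the rotation through $-\arg(\zeta+\epsilon\tilde\zeta)$, and on it $\chi=(\arg(\zeta+\epsilon\tilde\zeta))'$. The $\epsilon$-derivatives of these two quantities at $\epsilon=0$ are $-\Delta/|\zeta|^2$ and $(\Delta/|\zeta|^2)'$. Hence $V\chi=2\gamma-\Delta'/\Delta$, and $W^4$ is a constant multiple of $\Delta^2$. The frequencies of $\Delta$ are roots, so the claim follows.

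{\bf 2) The case $\beta(V)\neq0$.} Put $\kappa=1/\beta(V)$, $\widehat V=\kappa V$ and $E=[\widehat V,C]$. From \eqref{dphi}, \eqref{dtheta} and \eqref{C} we get
\[
\omega_1(E)=e_2,\quad\omega_2(E)=0,\quad\beta(E)=0,\quad\mu(E)=-\kappa'-\widehat V\chi .
\]
Evaluating $d\nu\equiv\beta\wedge\mu$ on $(\widehat V,E)$ and using \eqref{nu}, we get $\widehat V\chi-\gamma\kappa=\mu(E)$. Thus $2V\chi=\gamma-\kappa'/\kappa$, and $W^4$ is a constant multiple of $\kappa|\zeta|^3$.

Now $\kappa$ is the geodesic curvature of the curve $\{F=0\}$ in the fiber of $S$. So $\kappa|\zeta|$ is the second derivative of $F$ along the great circle tangent to this curve. In the frame \eqref{abn} this circle is generated by the rotation about the vector $i\bar\zeta/|\zeta|$. By the invariance of $F$,
\[
\kappa|\zeta|^3=H\bigl(i\bar\zeta e^{ia_1t},\,i\bar\zeta e^{ia_2t},\,i\bar\zeta e^{ia_3t}\bigr),\qquad
H(w)=\frac{d^2}{d\epsilon^2}\Big|_{\epsilon=0}F\bigl(g(0)\exp\epsilon w\bigr).
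\]
Here $H$ is a fixed real quadratic form, and the frequencies of its arguments are roots. This proves the claim.

If $W$ were not constant and $\omega$ were its largest frequency, then $4\omega$ would be a frequency of $W^4$, and $\rho$ would be resonant. So $W$ is constant. By \eqref{W}, only one of the $\zeta_j$ is nonzero, say $\zeta_3$. Hence $\chi=a_3$.

Consider the map $m=g_3e_1\colon S\to S^2$. Its differential is equivalent to $\Omega_3^\perp$. By \eqref{dF}, every covector conormal to $Q$ is a combination of $\vf_1$ and the components of $dm$. In particular, the two vectors with $\Omega_3=\omega_2=0$ and $\omega_1=e_2$ or $\omega_1=e_3$ are tangent to $Q$. Suppose that $c\neq0$ for some conormal covector. Then $\vf_1|_Q$ is a combination of the components of $dm$, and $d\vf_1$ must vanish on this pair of vectors. This contradicts \eqref{dphi}.

So $c=0$, and $Q$ is open in the preimage under $m$ of a curve or of a point. Moreover, the second component of $\Omega_3$ vanishes on $B$. Hence $g_3$ runs over the Frenet frames of that curve, or over the frames at that point. The first component of $\Omega_3(V)$ is $1$, so the parameter $\sigma$ can be chosen as in \eqref{curve}.
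\end{proof}

\section{The canonical flag of a parametrization}

In this section $D$ is an arbitrary rank 3 distribution on a manifold $M$, and $D^2=D+[D,D]$. For vectors $A,A'\in D_x$ we write $[A,A']$ for their bracket modulo $D_x$.

Let $\ell(v)\subset D$ be a family of plane fields depending on a parameter $v\in I$, such that the derivative $\partial_v\ell\colon\ell\to D/\ell$ is nonzero. The kernel of $\partial_v\ell$ is the \emph{characteristic line} of $\ell(v)$. Let $\pi\colon M\times I\to M$ be the projection. We call the rank 3 distribution $\pi_*^{-1}\ell(v)$ an \emph{extension} of $D$. Along a horizontal curve with noncharacteristic velocity, the condition $u\in\ell(v)$ locally determines $v$ as a function of order one. Hence an extension is absolutely equivalent to $D$.

Let $x$ be a parametrization of $D$ of height $r\geq1$, regarded as a submersion from an open subset of $J^r=J^r(\R,\R^2)$ to $M$. On $J^r$ put
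\[
\cV=\Bigl\langle\partial_{y_1^{(r)}},\partial_{y_2^{(r)}}\Bigr\rangle,\qquad
T_0=\partial_s+\sum_{k<r}\sum_i y_i^{(k+1)}\partial_{y_i^{(k)}},\qquad \cC=\cV+\langle T_0\rangle .
\]
Then $\cC^2=\cC+[\cV,T_0]$ and $[\cV,\cC^2]\subset\cC^2$. The total derivative $T$ maps into $D$ for all values of $y^{(r+1)}$ in an open set, so $x_*\cC\subset D$. If two vector fields $\tilde A,\tilde A'$ map into $D$, then
\begin{equation}\label{nat}
x_*[\tilde A,\tilde A']\equiv[x_*\tilde A,x_*\tilde A']\mod D,
\end{equation}
as one sees by differentiating the pullback of a form annihilating $D$.

We call $x$ \emph{regular} if $x_*\cV$ is a line $\langle\xi\rangle$, the space $\ell=x_*\cC$ is a plane, and the map $[\xi,\cdot\,]\colon D/\langle\xi\rangle\to D^2/D$ is injective. In this case $\langle\xi\rangle\subset\ell$ is the \emph{canonical flag} of $x$. Note that $\ell=\langle\xi,u\rangle$. Choose a basis $X,Y$ of $\cV$ with $x_*X=\xi$ and $x_*Y=0$, and put $L=D+[\ell,\ell]$.

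\begin{lemma}\label{reg}
\begin{enumerate}
\item If $D^2$ has rank 6, then every parametrization is regular.
\item If $x$ is regular, then $\ell$ is constant along $Y$, and $x_*\cC^2=\ell+\langle x_*[X,T_0]\rangle\subset L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\cV_k$ be the involutive distribution on $J^\infty(\R,\R^2)$ spanned by all $\partial_{y_i^{(j)}}$ with $j\geq k$. If $x_*\cV_k\subset D$, then by \eqref{nat} the bracket vanishes on $x_*\cV_k$, so this space is at most a line. In particular $x_*\cV=\langle\xi\rangle$.

Suppose that $\xi$ is proportional to $u$. If $x_*\cV_k=\langle u\rangle$ with $k\geq1$, then $\cV_{k-1}=\cV_k+[\cV_k,T]$ maps into $D$ by \eqref{nat}, and therefore $x_*\cV_{k-1}=\langle u\rangle$. By induction $x$ has rank one, which is absurd. So $\ell$ is a plane. The injectivity of $[\xi,\cdot\,]$ is automatic.

(2) By \eqref{nat}, $x_*\cC^2\subset L$ and $A:=x_*[Y,T_0]\in D$. Since $[X,[Y,T_0]]\in\cC^2$, we have $[\xi,A]\in L/D=[\xi,\ell]$. So $A\in\ell$. The derivatives of $x_*T_0$ and $x_*X$ along $Y$ are $A$ and $x_*[Y,X]$, and both lie in $\ell$.
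\end{proof}

Let $x$ be regular. Choose the basis in \eqref{sys} so that $\ell$ is spanned by
\[
b=f_0+q_0f_2,\qquad w=f_1+pf_2 .
\]
Then $u=b+u_1w$ and $q_0=u_2-pu_1$. For $A\in\ell$ let $\tilde A\in\cC$ denote any vector with $x_*\tilde A=A$. By Lemma \ref{reg} the formulas
\[
\tau(A,w)=\tilde Ap,\qquad\tau(A,b)=\tilde Aq_0
\]
define a bilinear form $\tau$ on $\ell$, which is a function on $J^r$. Define also
\[
z\colon\ell\to TM/L,\qquad z(A)=x_*[\tilde A,[\tilde b,\tilde w]]\mod L .
\]
If $\tilde b,\tilde w$ are replaced by other sections of $\cC$ projecting to a basis of $\ell$, their bracket is multiplied by a nonzero function, modulo fields mapping into $\ell$. So $z$ is only rescaled. Since $[X,\cC^2]\subset\cC^2$, we have
\begin{equation}\label{zxi}
z(\xi)=0 .
\end{equation}

To compute $z$, note that
\[
x_*[\tilde b,\tilde w]=[f_0,f_1]+p[f_0,f_2]-q_0[f_1,f_2]+\bigl(\tau(b,w)-\tau(w,b)\bigr)f_2,
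\]
where the brackets on the right are those of vector fields. Taking one more bracket, we obtain
\[
z(A)=z^0(A)+\tau(A,w)[b,f_2]-\tau(A,b)[w,f_2]+\bigl(\tau(b,w)-\tau(w,b)\bigr)[A,f_2],
\]
where $z^0$ depends only on $x$ and $\ell$. In particular, if $A\wedge a=b\wedge w$, then
\begin{equation}\label{z}
z(A)=z^0(A)+\bigl(2\tau(A,a)-\tau(a,A)\bigr)[A,f_2]-\tau(A,A)[a,f_2].
\end{equation}

The plane $\ell$ contains $u$, so its order as a function on $J^\infty(D)$ is at least one. Along the fibers of $J^{r+1}\to J^r$ the velocity $u$ moves in $\ell$, while $\ell$ stays fixed. Therefore, if $\ell$ has order one, its values over each point of $M$ form a one-parameter family $\ell(v)$.

\begin{theorem}\label{flag}
Assume that $D^2$ has rank 6. Then for every parametrization of $D$ the plane $\ell$ has order one, and either $z\equiv0$ or $\xi$ spans the characteristic line of $\ell$.
\end{theorem}

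\begin{proof}
We call a regular parametrization of a rank 3 distribution \emph{nondegenerate} if either $D^2$ has rank 6 or $z(\ell)\not\subset D^2/L$. Steps 1 and 2 apply to any nondegenerate parametrization. For a tangent vector $\delta$ of the jet space we write $\delta h$ for the derivative of a function $h$ along $\delta$.

\medskip
{\bf Step 1. Forbidden variations.}
Fix $a\in\ell$ with $\xi\wedge a=b\wedge w$. We call $\delta$ \emph{forbidden} if $\delta x=0$, $\delta\ell=0$ and
\begin{equation}\label{forb}
\delta\tau(\xi,\xi)=0,\qquad\delta\tau(\xi,a)\,\delta\tau(a,\xi)\leq0,\qquad\bigl(\delta\tau(\xi,a),\delta\tau(a,\xi)\bigr)\neq(0,0).
\end{equation}
Here $\delta\tau$ is the derivative of the bilinear form, with the arguments kept fixed. We claim that \emph{forbidden vectors cannot exist at all points of an open set}.

Indeed, differentiating \eqref{zxi} along a forbidden vector and using \eqref{z}, we get
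\[
z(\delta\xi)=-\bigl(2\delta\tau(\xi,a)-\delta\tau(a,\xi)\bigr)[\xi,f_2].
\]
The coefficient is nonzero by \eqref{forb}, and $[\xi,f_2]\neq0$ in $D^2/L$ by regularity. Thus $\xi$ and $\delta\xi$ span $\ell$, and $z(\ell)=\langle[\xi,f_2]\rangle\subset D^2/L$.

By nondegeneracy, $D^2$ then has rank 6. So $A\mapsto[A,f_2]$ identifies $\ell$ with $D^2/L$, and $z$ becomes a nilpotent endomorphism of $\ell$. Hence $\operatorname{tr}z=0$ on the open set. But by \eqref{z}
\[
\delta\operatorname{tr}z=3\bigl(\delta\tau(\xi,a)-\delta\tau(a,\xi)\bigr),
\]
which is nonzero by \eqref{forb}. This proves the claim.

\medskip
{\bf Step 2. The plane $\ell$ has order one.}
In this step a prime denotes the total derivative $d/dt$. The function $u_1$ has height exactly $r+1$, so $u_1^{(m)}$ has height exactly $r+m+1$. Choose $X_m\in\cV_{r+m+1}$ with $X_mu_1^{(m)}=1$. This field annihilates all functions of height at most $r+m$. We have
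\[
p'=\tau(b,w)+u_1\tau(w,w),\qquad q_0'=\tau(b,b)+u_1\tau(w,b),
\]
and $p,q_0,\tau$ have height at most $r$. Put
\[
q_m=u_2^{(m)}-pu_1^{(m)}=q_0^{(m)}+\sum_{k=1}^m\binom mk p^{(k)}u_1^{(m-k)} .
\]
Then $q_m$ has height at most $r+m$, $q_1=\tau(u,u)$, and
\begin{equation}\label{Km}
X_{m-1}q_m=K_m:=m\,\tau(u,w)+\tau(w,u),\qquad m\geq1 .
\end{equation}

Assume that $\ell$, or equivalently $p$, has order $j+1$ with $j\geq1$. The equation $X_jp=0$ reads $\partial p/\partial u_1^{(j)}+p\,\partial p/\partial u_2^{(j)}=0$. Hence $\partial p/\partial u_2^{(j)}\neq0$, and
\[
x,\quad p,\quad q_0,\dots,q_{j-1},\quad u_1,\dots,u_1^{(j)}
\]
are coordinates on the jets of order $j+1$. Express $q_j$ in these coordinates. Since $X_jq_j=0$, it does not depend on $u_1^{(j)}$. By \eqref{Km}, $K_j=\partial q_j/\partial u_1^{(j-1)}$. In particular, $K_j$ has order at most $j+1$ and does not depend on $u_1^{(j)}$.

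We show that
\begin{equation}\label{Kj}
K_j\text{ is a function of }x,\ p,\ q_0,\ u_1,\ q_1 .
\end{equation}
Let $m\leq j-1$ be the largest index such that $K_j$ depends on $u_1^{(m)}$ or $q_m$. The height of $K_j$ is at most $r+1$. If $m\geq1$, then $X_mK_j=0$, so $K_j$ does not depend on $u_1^{(m)}$. If $m\geq2$, then also
\[
0=X_{m-1}K_j=\frac{\partial K_j}{\partial u_1^{(m-1)}}+K_m\frac{\partial K_j}{\partial q_m},
\]
so $K_m$ has order at most $j+1$. This is impossible, because $K_j-K_m=(j-m)p'$ has order $j+2$. This proves \eqref{Kj}.

Let $\Pi$ be the space of all forms $\delta\tau$ with $\delta x=0$ and $\delta\ell=0$. It depends only on the point of $J^r$. Adding a multiple of $X_0$ to $\delta$, we may always assume that $\delta u_1=0$. Over a fixed point of $J^r$ the vector $u=b+u_1w$ runs over an open segment. For every $u$ in this segment we have the following two properties.
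\begin{itemize}
\item[(a)] If $\psi\in\Pi$ and $\psi(u,u)=0$, then $j\psi(u,w)+\psi(w,u)=0$. This follows from \eqref{Kj}.
\item[(b)] There is $\psi\in\Pi$ with $\psi(u,u)=0$ and $\psi(u,w)\neq0$. Take $\delta=\partial/\partial u_2^{(j+1)}$, for which $\delta q_1=0$ and $\delta p'\neq0$.
\end{itemize}

If $j=1$, then $q_1$ is a function of $x,p,q_0,u_1$. So $\psi(u,u)=0$ for all $\psi\in\Pi$ and all $u$ in the segment, and $\Pi$ consists of skew-symmetric forms. By (b) it contains a nonzero one, which satisfies \eqref{forb}.

Let $j\geq2$. For $\psi\in\Pi$ denote by $\psi^+$ its symmetric part, and put
\[
c(\psi)=\tfrac12\bigl(\psi(b,w)-\psi(w,b)\bigr),\qquad\Delta(\psi)=\psi^+(b,w)^2-\psi^+(b,b)\psi^+(w,w).
\]
If $\psi(u,u)=0$, then $\Delta(\psi)=\psi^+(u,w)^2$, and (a) reads
\[
(j+1)\psi^+(u,w)+(j-1)c(\psi)=0 .
\]
In particular, $\Pi$ contains no nonzero skew-symmetric form. Then (b) implies $\dim\Pi\geq2$, because a nonzero quadratic form has at most two roots.

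For the form in (b), $u$ is a simple root of $\psi^+$. So all nearby elements of $\Pi$ have a root in the segment. Therefore the polynomial identity
\begin{equation}\label{disc}
c(\psi)^2=k^2\Delta(\psi),\qquad k=\frac{j+1}{j-1}>1,
\end{equation}
holds on an open subset of $\Pi$, and hence on all of $\Pi$. Also $c\not\equiv0$ on $\Pi$.

There is $\psi\in\Pi$ with $\psi(\xi,\xi)=0$ and $c(\psi)\neq0$. To see this, take $\psi_0\neq0$ in $\Pi$ with $\psi_0(\xi,\xi)=0$. If $c(\psi_0)\ne0$, we are done. Otherwise \eqref{disc} gives $\psi_0^+(\xi,\cdot)=0$, and so $\psi_0^+(a,a)\neq0$. Take any $\psi\in\Pi$ with $c(\psi)\neq0$. By \eqref{disc}, the expression
\[
\Delta(\psi+\epsilon\psi_0)=\Delta(\psi)-\epsilon\,\psi_0^+(a,a)\,\psi(\xi,\xi)
\]
does not depend on $\epsilon$. Hence $\psi(\xi,\xi)=0$. For such a form $\psi$,
\[
\psi(\xi,a)\psi(a,\xi)=\Delta(\psi)-c(\psi)^2<0 .
\]

So for every $j\geq1$ a forbidden vector exists at each point, contrary to Step 1.

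\medskip
{\bf Step 3. Iteration.}
Let $x_0=x$ be the given parametrization of $D_0=D$. (Within this step the index of $D_k$ counts extensions.) By Step 2 its plane $\ell_0$ has order one. Assume that $z_0\neq0$ and that $\xi_0$ is not characteristic.

Suppose that we have a parametrization $x_k$ of $(M_k,D_k)$ of height $r$ with the following properties:
\begin{center}
$x_k$ is nondegenerate, $\quad z_k\neq0,\quad$ $\xi_k$ is not characteristic.
\end{center}
Let $(M_{k+1},D_{k+1})$ be the extension defined by the family $\ell_k(v)$, and let $x_{k+1}=(x_k,v)$ be its parametrization. We show that $x_{k+1}$ has the same properties.

By Lemma \ref{reg}, $x_{k+1}$ has height $r$ and is constant along $Y$. So $\ell_{k+1}=(x_{k+1})_*\cC$ is a plane projecting isomorphically onto $\ell_k$. Modulo $D_{k+1}$, the bracket of $\xi_{k+1}$ with $\partial_v$ is $-\partial_v\ell_k(\xi_k)$, a nonzero element of $D_k/\ell_k$. Its bracket with the velocity projects to $[\xi_k,u]$, which is nonzero modulo $D_k$. Hence $x_{k+1}$ is regular and $D_{k+1}^2=\pi_*^{-1}L_k$. By the definition of $z$, the map $z_{k+1}$ taken modulo $D_{k+1}^2$ is a nonzero multiple of $z_k$. So $x_{k+1}$ is nondegenerate and $z_{k+1}\neq0$. By Step 2, $\ell_{k+1}$ has order one.

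It remains to check that $\xi_{k+1}$ is not characteristic. Write
\[
\ell_{k+1}=\{A+\lambda(A)\partial_v:A\in\ell_k\}.
\]
The linear form $\lambda$ depends on the point of $M_{k+1}$ and on the parameter $\tilde v$ of the family $\ell_{k+1}$. Choose $\delta$ with $\delta x_{k+1}=0$ and $\delta\tilde v=1$. Then $\delta\lambda\neq0$ and
\[
\delta\tau_k(A,A')=\delta\lambda(A)\;\partial_v\ell_k(A'),
\]
where $D_k/\ell_k$ is identified with $\R$ by means of $f_2$. If $\xi_{k+1}$ were characteristic, we would have $\delta\lambda(\xi_k)=0$. Then $\delta\tau_k(\xi_k,\cdot)=0$ and $\delta\tau_k(a,\xi_k)\neq0$, so $\delta$ would be forbidden for $x_k$. This contradicts Step 1.

Thus the construction continues indefinitely. But $\dim M_k=\dim M+k$, while each $x_k$ is a submersion defined on an open subset of the fixed manifold $J^r$. This contradiction completes the proof.
\end{proof}

\section{Symmetric models}

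We return to the distributions $D_\rho$ and to the notation of Section 2.

\begin{lemma}\label{back}
Assume that $a_3\neq0$. Let $g_3(\sigma)$ satisfy \eqref{curve}, and let $D_B$ be the distribution $\{\omega_2=0,\ \theta_3=0\}$ on $B=G\times G\times\{g_3(\sigma)\}$. Define
\[
\Phi^{-1}d\Phi=(ce_1+\ve e_3)\,d\sigma,\qquad c=\frac{a_1-a_2}{3a_3},\qquad R=\operatorname{diag}(-1,-1,1),
\]
\[
h_1=g_1\Phi(\sigma)^{-1},\qquad h_2=g_2R\,\Phi(\sigma)^{-1}.
\]
Then on $D_B$
\begin{equation}\label{h}
h_1^{-1}dh_1=(a_1-a_3)\bv,\quad h_2^{-1}dh_2=-(a_2-a_3)\bv,\quad \bv=\Phi\Bigl(\omega_1-\frac{2\,d\sigma}{3a_3}\,e_1\Bigr).
\end{equation}
The distribution $D_B$ is an extension of $D_\rho$ via the projection $B\to M$, and an extension of $D_{-\rho}$ via $h=(h_1,h_2)$.
\end{lemma}

\begin{proof}
On $D_B$ we have $\Omega_j=(e_1+\ve e_3)d\sigma+(a_j-a_3)\omega_1$ and $R\omega_1=-\omega_1$. Hence
\begin{align*}
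h_1^{-1}dh_1&=\Phi\bigl((1-c)e_1d\sigma+(a_1-a_3)\omega_1\bigr),\\
h_2^{-1}dh_2&=\Phi\bigl(-(1+c)e_1d\sigma-(a_2-a_3)\omega_1\bigr).
\end{align*}
Since $a_1+a_2+a_3=0$, we have $1-c=\frac{2(a_3-a_1)}{3a_3}$ and $1+c=\frac{2(a_3-a_2)}{3a_3}$. This gives \eqref{h}.

Thus $D_B$ is the extension of $D_\rho$ by the planes orthogonal to $g_3(\sigma)e_3$. In the coordinates $(h,\sigma)$ it is the extension of $D_{-\rho}$ by the planes orthogonal to $\Phi(\sigma)e_3$. The $\sigma$-derivatives of these two normals are $-g_3e_2$ and $-c\,\Phi e_2$, and both are nonzero.
\end{proof}

The passage from $\rho$ to $-\rho$ reflects $a_2$ in the point $a_3$. If $a_3$ is the middle one of the three numbers, this replaces the longer gap by the difference of the gaps, so $d$ decreases by one. Otherwise it is the inverse of such a step, and $d$ increases by one.

The distribution $D_{-1}$ is locally the model with $\mathfrak{so}(4,3)$ symmetry studied by Bryant \cite{B}. We verify directly what we need about it.

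\begin{lemma}\label{base}
Near every jet from an open dense set, $D_{-1}$ has a parametrization of height 4.
\end{lemma}

\begin{proof}
Identify $G\times G$ locally with $SO(4)$ by letting a pair of unit quaternions act as $\eta\mapsto q_1\eta q_2^{-1}$. Let $e_0$ be the unit quaternion $1$. The horizontal curves are the curves $O(t)\in SO(4)$ with $O^{-1}\dot O\in e_0\wedge\R^4$.

For the Cayley transform $O=(1+A)(1-A)^{-1}$ we have $O^{-1}\dot O=2(1+A)^{-1}\dot A(1-A)^{-1}$. So the condition becomes $\dot A\in(e_0+Ae_0)\wedge\R^4$. Writing $A=x\wedge e_0+Z$ with $x\in\R^3$ and $Z\in\bigwedge^2\R^3$, we get $\dot Z=\dot x\wedge x$. After adding quadratic polynomials in $x$ to the entries of $Z$ and rescaling, this system takes the form
\[
dz_1=x_2\,dx_3,\qquad dz_2=x_3\,dx_1,\qquad dz_3=x_2\,dx_1 .
\]
Put $s=x_1$, $y_1=z_2$ and $y_2=z_3\,dx_3/dx_1-z_1$. With primes denoting $d/ds$, wherever $y_1'''\neq0$ the system is equivalent to
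\[
x_3=y_1',\qquad z_3=y_2'/y_1''',\qquad x_2=z_3',\qquad z_1=z_3y_1''-y_2,
\]
with arbitrary functions $y_1,y_2$.
\end{proof}

\begin{proposition}\label{descent}
Assume that $\rho$ is not resonant and that $D_\rho$ has a parametrization of height $r$. Then some $D_{\rho'}$ with $d(\rho')\geq d(\rho)-1$ has a parametrization of height at most $r-1$.
\end{proposition}

\begin{proof}
Lift the parametrization to a map $g$ from $J^r$ to $P$ such that the first vector of the frame spans $\langle\xi\rangle$ and the first two span $\ell$. Pull back all forms by $g$. Normalize $X$ by $\omega_1(X)=e_1$, choose $U\in\cC$ with $\omega_1(U)=e_2$, and put $N=[X,U]$. By \eqref{dphi} and \eqref{dtheta},
\begin{equation}\label{N}
\omega_2(N)=e_3,\qquad k:=-\theta_3(N)=\nu(U)-\mu(X).
\end{equation}
The space $L$ is given by $\vf_1=\vf_2=0$. So, up to a nonzero factor, the components of $z(A)$ are
\begin{equation}\label{zcomp}
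d\vf_1(\tilde A,N)=\nu(\tilde A)+k\,\theta_2(\tilde A),\qquad d\vf_2(\tilde A,N)=\mu(\tilde A)-k\,\theta_1(\tilde A).
\end{equation}
Hence \eqref{zxi} gives
\begin{equation}\label{X}
\nu(X)=0,\qquad\mu(X)=k,\qquad\nu(U)=2k .
\end{equation}

{\bf Step 1. The case $z\equiv0$ is impossible.}
In this case \eqref{zcomp} also gives $\nu(U)=-k$ and $\mu(U)=0$. So $k=0$, and $\mu,\nu$ vanish on $X$ and $U$. By Theorem \ref{flag}, the frames whose first two vectors span one of the planes $\ell$ form a hypersurface in $P$. This hypersurface is then tangent to the left invariant distribution spanned by
\[
(a_1e_1,a_2e_1,a_3e_1),\qquad(a_1e_2,a_2e_2,a_3e_2),\qquad(e_3,e_3,e_3).
\]
The brackets of these elements give $(a_j^{2n}e_3)_j$, $(a_j^{2n+1}e_1)_j$ and $(a_j^{2n+1}e_2)_j$ for all $n\geq0$. The numbers $a_j^2$ are distinct and nonzero, so this distribution is bracket generating. This is a contradiction.

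{\bf Step 2. The image of $g$ is an abnormal family satisfying \eqref{key}.}
By Theorem \ref{flag} and Step 1, $\xi$ is characteristic. So the image of $g$ is a 7-dimensional submanifold $B$ as in Section 2.2.

If $\beta(V)\neq0$, subtract from $g_*X$ a multiple of $V$ so as to annihilate $\beta$. Since $\nu(X)=0$, the result projects to a tangent vector of $Q$ in the abnormal direction. If $\beta(V)\equiv0$, the first vector of the frame is a vector field on $M$. The equation $\nu(X)=0$ says that its derivative along itself, with respect to the connection $\omega_0$, is orthogonal to the third vector of the frame. The third vector rotates along the fibers of $B$, so this derivative is zero. In both cases $B$ is an abnormal family.

By \eqref{nu}, \eqref{X} and \eqref{C},
\begin{equation}\label{gX}
k=\tfrac12\chi,\qquad g_*X=C+\tfrac32\chi V .
\end{equation}
By Lemma \ref{reg} and \eqref{N}, the form $\theta_3+k\vf_3$ annihilates $\cC^2$. Since $X$, $N$ and $[X,N]$ lie in $\cC^2$, its differential vanishes on $(X,N)$. The forms $\vf_1,\vf_2$ vanish on both vectors, so \eqref{MC} gives
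\[
0=d(\theta_3+k\vf_3)(X,N)=\nu(N)-2k\,\theta_2(N)+Xk .
\]
By \eqref{nu}, $\nu(N)=\chi\theta_2(N)-\gamma k+\chi'+2\gamma\chi$. Substituting \eqref{gX}, we obtain
\[
\tfrac32\chi'+\tfrac32\gamma\chi+\tfrac34\chi V\chi=0,
\]
which is \eqref{key}.

{\bf Step 3. Lowering the height.}
By Proposition \ref{class}, after renumbering, $\chi=a_3$ and $B$ is as in Lemma \ref{back}. The map $g$ is a parametrization of the extension $D_B$. So $h\circ g$ is a parametrization of $D_{\rho'}$, where $\rho'$ is obtained by reflecting $a_2$ in $a_3$. In particular, $d(\rho')\geq d(\rho)-1$.

The map $g$ is constant along $Y$. By \eqref{curve} and \eqref{X},
\[
X\sigma=\mu(X)+a_3=\tfrac32a_3 .
\]
Since $\omega_1(X)=e_1$, formula \eqref{h} shows that $h\circ g$ is constant along $X$ as well. So it does not depend on $y^{(r)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) We prove by induction on $r$ that a parametrization of height $r$ satisfies $r\geq d(\rho)-2$. We always have $r\geq2$, because $\dim J^r=2r+3\geq6$. This settles the case $d(\rho)\leq4$. If $d(\rho)\geq5$ or $d(\rho)=\infty$, then $\rho$ is not resonant by \eqref{res}. Proposition \ref{descent} and the induction hypothesis give $r-1\geq d(\rho)-3$. In particular, $D_\rho$ is not flat for irrational $\rho$.

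(2) We use induction on $d(\rho)$. If $d(\rho)=0$, then the gaps are equal, $D_\rho$ is diffeomorphic to $D_{-1}$, and Lemma \ref{base} applies. Otherwise number the $a_j$ so that $a_3$ is the middle one. Then $a_3\neq0$. Lemma \ref{back} with $\ve=0$ gives, near generic jets, an absolute equivalence with a distribution for which $d$ is smaller by one. The point of $M$ is a function of $h$ and $\sigma$, and $\sigma$ has order one with respect to $h$. So the height increases by at most one.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) Let the flat outputs of a parametrization of height $r$ have order at most $q$. Consider the $2r+3$ coordinates of $J^r$ together with the $q+r$ functions $u_1,\dots,u_1^{(q+r-1)}$. The latter have distinct heights greater than $r$, so all these functions are independent. They all have order at most $q+r$, and the space of jets of that order has dimension $6+2(q+r)$. Hence $r\leq q+3$. For $\rho=N$, Theorem \ref{main} gives $r\geq N-4$, so $q\geq N-7$.

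(2) In a fixed chart, $D_\rho$ has a basis whose jets at the identity depend polynomially on $\rho$. A criterion of the stated form would therefore define a semialgebraic set of values of $\rho$. The set $\mathbb Q\setminus\{0,1\}$ is not semialgebraic.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP} D. Avanessoff, J.-B. Pomet, \emph{Flatness and Monge parameterization of two-input systems, control-affine with 4 states or general with 3 states}, ESAIM Control Optim. Calc. Var. 13 (2007), 237--264.

\bibitem{B} R. Bryant, \emph{Conformal geometry and 3-plane fields on 6-manifolds}, RIMS K\^oky\^uroku 1502 (2006), 1--15.

\bibitem{C} \'E. Cartan, \emph{Sur l'\'equivalence absolue de certains syst\`emes d'\'equations diff\'erentielles et sur certaines familles de courbes}, Bull. Soc. Math. France 42 (1914), 12--48.

\bibitem{DZ} B. Doubrov, I. Zelenko, \emph{On local geometry of rank 3 distributions with 6-dimensional square}, arXiv:0807.3267.

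\bibitem{FLMR} M. Fliess, J. L\'evine, P. Martin, P. Rouchon, \emph{A Lie--B\"acklund approach to equivalence and flatness of nonlinear systems}, IEEE Trans. Automat. Control 44 (1999), 922--937.

\bibitem{FLMR2} M. Fliess, J. L\'evine, P. Martin, P. Rouchon, \emph{Some open questions related to flat nonlinear systems}, in: Open Problems in Mathematical Systems and Control Theory, Springer, 1999, 99--103.

\bibitem{H} D. Hilbert, \emph{\"Uber den Begriff der Klasse von Differentialgleichungen}, Math. Ann. 73 (1912), 95--108.

\bibitem{KZ} W. Kry\'nski, I. Zelenko, \emph{Canonical frames for distributions of odd rank and corank 2 with maximal first Kronecker index}, J. Lie Theory 21 (2011), 307--346.

\bibitem{MMR} P. Martin, R. M. Murray, P. Rouchon, \emph{Flat systems, equivalence and trajectory generation}, CDS Technical Report, California Institute of Technology, 2003.

\bibitem{MR} P. Martin, P. Rouchon, \emph{Any (controllable) driftless system with $m$ inputs and $m+2$ states is flat}, Proc. 34th IEEE Conference on Decision and Control, 1995.

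\bibitem{P1} J.-B. Pomet, \emph{On dynamic feedback linearization of four-dimensional affine control systems with two inputs}, ESAIM Control Optim. Calc. Var. 2 (1997), 151--230.

\bibitem{P2} J.-B. Pomet, \emph{A necessary condition for dynamic equivalence}, SIAM J. Control Optim. 48 (2009), 925--940.

\bibitem{R} P. Rouchon, \emph{Necessary condition and genericity of dynamic feedback linearization}, J. Math. Systems Estim. Control 5 (1995), 345--358.

\bibitem{S} W. M. Sluis, \emph{A necessary condition for dynamic feedback linearization}, Systems Control Lett. 21 (1993), 277--283.

\end{thebibliography}
\end{document}
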